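\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\d}{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title{Time-insensitive Harnack estimates for general stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

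\begin{abstract}
We prove Harnack estimates without waiting-time for nonnegative global solutions to nonlocal parabolic equations whose jump measure is comparable to an arbitrary nondegenerate symmetric stable L\'evy measure. The spectral measure may be singular and the coefficients are merely measurable. We also obtain sharp two-sided bounds for the fundamental solution, which confirm a conjecture of Kassmann, Kim and Kumagai. For a wider class of kernels we give a necessary and sufficient condition for the Harnack estimate. It shows that the extension expected by Liao and Weidner is false.
\end{abstract}

\maketitle

\section{Introduction}

For second order parabolic equations, the Harnack inequality bounds a nonnegative solution by its values at strictly later times, and this delay cannot be removed \cite{Mos64}. Liao and Weidner \cite[Theorem 1.1]{LiWe24} showed that the delay disappears for global solutions to nonlocal equations with a symmetric measurable kernel comparable to $|x-y|^{-d-2s}$, where $s\in(0,1)$. They proved that nonnegative solutions in $(0,\tau]\times\R^d$ satisfy
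\begin{equation}\label{eq:H}
\sup_{(\frac14\tau,\tau]\times B_{\tau^{1/2s}}(x_o)}u\le c\inf_{(\frac34\tau,\tau]\times B_{\tau^{1/2s}}(x_o)}u
\end{equation}
and
\begin{equation}\label{eq:R}
\tau\int_{\R^d}\frac{u(\tau,y)}{(\tau^{1/2s}+|y-x_o|)^{d+2s}}\d y\le c\inf_{(\frac34\tau,\tau]\times B_{\tau^{1/2s}}(x_o)}u,
\end{equation}
and that the left-hand side of \eqref{eq:R} also controls the supremum in \eqref{eq:H}. They left open what becomes of \eqref{eq:H} and \eqref{eq:R} without the pointwise lower bound on the kernel.

\subsection{Main results}

In this article we dispense with both pointwise bounds. We study
\begin{equation}\label{eq:PDE}
\partial_tu-\cL_tu=0\quad\text{in }(0,T]\times\R^d,
\qquad
-\cL_tu(x)=\mathrm{p.v.}\int_{\R^d}(u(x)-u(y))\,a(t,x,y)J(x,\mathrm{d}y).
\end{equation}
Here $J$ is a kernel such that $J(x,\mathrm{d}y)\d x$ is a symmetric measure that does not charge the diagonal. The Borel coefficient $a$ satisfies, for some $0<\lambda\le1\le\Lambda$,
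\begin{equation}\label{eq:a}
\lambda\le a(t,x,y)=a(t,y,x)\le\Lambda .
\end{equation}
We call $J$ \emph{stable} if $J(x,E)=\nu(E-x)$, where
\begin{equation}\label{eq:stable}
\nu(E)=\int_{\Sph}\int_\R\chi_E(\rho\omega)\frac{\d\rho}{|\rho|^{1+2s}}\,\sigma(\mathrm{d}\omega),
\quad \sigma(\Sph)\le\Lambda,\quad \inf_{|e|=1}\int_{\Sph}(e\cdot\omega)^2\sigma(\mathrm{d}\omega)\ge\lambda .
\end{equation}
Every nondegenerate symmetric $2s$-stable L\'evy measure has this form. The measure $\sigma$ may vanish on open sets, have atoms, or live on a Cantor set. We denote by $h_t$ the corresponding stable density, that is,
\[
\widehat{h_t}=e^{-t\psi},\qquad \psi(\xi)=\int_{\R^d}(1-\cos\xi\cdot z)\,\nu(\mathrm{d}z).
\]

\begin{theorem}[time-insensitive Harnack inequality]\label{thm:main}
Assume \eqref{eq:a} and \eqref{eq:stable}, and let $\theta\in(0,1)$. There is $c=c(d,s,\lambda,\Lambda,\theta)$ with the following property. If $u\ge0$ is a global weak solution to \eqref{eq:PDE} in the sense of Definition~\ref{def:sol}, then for all $0<t_o\le\tau\le T$ and $x_o\in\R^d$,
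\begin{equation}\label{eq:main}
c^{-1}\sup_{[\theta\tau,\tau]\times B_{\tau^{1/2s}}(x_o)}u\le\int_{\R^d}h_\tau(x_o-y)\,u(t_o,y)\d y\le c\inf_{[\theta\tau,\tau]\times B_{\tau^{1/2s}}(x_o)}u .
\end{equation}
\end{theorem}

When $\sigma$ is the surface measure, $h_\tau(x)$ is comparable to $\tau(\tau^{1/2s}+|x|)^{-d-2s}$, and we recover \cite[Theorem 1.1]{LiWe24}. In general Theorem~\ref{thm:main} cannot be derived from a Harnack inequality for local solutions. Such an inequality fails, even with a waiting-time, for $\sum_i(-\partial_i^2)^s$ when $d\ge2$; see \cite{BaCh10,KaSc14}.

The second result identifies the weight in \eqref{eq:main}, and with it the fundamental solution $p_{\eta,t}(x,y)$ of \eqref{eq:PDE}. Define the finite measure
\begin{equation}\label{eq:mu}
\mu(E)=\int_{\Sph}\int_\R\chi_E(\rho\omega)\frac{\d\rho}{(1+|\rho|)^{1+2s}}\,\sigma(\mathrm{d}\omega),
\qquad\text{and set}\qquad g(x)=\mu^{*d}(B_1(x)),
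\end{equation}
where $\mu^{*d}$ is the $d$-fold convolution power.

\begin{theorem}[two-sided bounds]\label{thm:hk}
Assume \eqref{eq:a} and \eqref{eq:stable}. Then, for all $\eta\in\R$, $t>0$ and a.e.\ $(x,y)$,
\[
p_{\eta,\eta+t}(x,y)\asymp h_t(x-y)\asymp t^{-\frac d{2s}}\,g\Big(\frac{x-y}{t^{1/2s}}\Big),
\]
with constants depending only on $d,s,\lambda,\Lambda$. Moreover, $g(x)\ge c^{-1}(1+|x|)^{-d(1+2s)}$.
\end{theorem}

For time-independent coefficients, the first comparison was conjectured by Kassmann, Kim and Kumagai \cite[Section 1]{KKK22}. It was known for the isotropic measure \cite{ChKu03,LiWe25}, for the coordinate axes \cite{Xu13,KKK22} and for cones \cite{Kan21}. The two theorems give the following extension of the sharp estimate in \cite[Section 1.4]{LiWe25}.

\begin{corollary}[global Harnack estimate]\label{cor:global}
In the setting of Theorem~\ref{thm:main}, there is $c=c(d,s,\lambda,\Lambda)$ such that for all $0<t\le\tau\le T$ and a.e.\ $x,y\in\R^d$,
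\[
u(t,x)\le c\,\frac{t^{-d/2s}}{h_\tau(x-y)}\,u(\tau,y).
\]
For every operator in this class the estimate is optimal up to the value of $c$.
\end{corollary}

\subsection{Extension of the main results}

In \cite[Section 1.2]{LiWe24} the authors consider kernels with a density $K$ satisfying, for all balls $B$, all $v\in H^s(B)$ and all $\varrho\le\frac14\wedge\frac{|x-y|}4$,
\begin{gather}
K(x,y)\le\Lambda|x-y|^{-d-2s},\qquad \iint_{B\times B}(v(x)-v(y))^2K(x,y)\d y\d x\ge\lambda[v]^2_{H^s(B)},\label{eq:LW}\\
K(x,y)\le\frac{\Lambda}{|B_\varrho|}\int_{B_\varrho(x)}K(z,y)\d z.\label{eq:UJS}
\end{gather}
They expect \eqref{eq:H} and \eqref{eq:R} to hold in this class. We decide which of these kernels satisfy \eqref{eq:H}, in a framework that also contains singular measures.

Assume that for all $r>0$, $x\in\R^d$ and $v\in H^s(\R^d)$,
\begin{gather}
\int_{\R^d}\Big(1\wedge\frac{|x-y|^2}{r^2}\Big)J(x,\mathrm{d}y)\le\Lambda r^{-2s},\tag{J1}\label{J1}\\
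\lambda[v]^2_{H^s(B_r(x))}\le\cE_{B_{\Lambda r}(x)}(v),\qquad \cE_{\R^d}(v)\le\Lambda[v]^2_{H^s(\R^d)},\tag{J2}\label{J2}
\end{gather}
where $\cE_\Omega(v)=\int_\Omega\int_\Omega(v(x)-v(y))^2J(x,\mathrm{d}y)\d x$. For $i\in\Z^d$ let $Q_i=i+[0,1)^d$. We record the jumps between the cubes $rQ_i$ in the symmetric matrix
\[
m_r(i,j)=\begin{cases}1&\text{if }|i-j|_\infty\le1,\\[2pt]
\displaystyle r^{2s-d}\int_{rQ_i}J(x,rQ_j)\d x&\text{if }|i-j|_\infty\ge2.\end{cases}
\]
Powers of $m_r$ are matrix powers, and inequalities between matrices are meant entrywise. Our third assumption, at a given scale $r$, is
\begin{equation}\tag{J3}\label{J3}
r^{2s}J(x,rQ_j)\le\Lambda\,m_r^2(i,j)\qquad\text{for a.e.\ }x\in rQ_i,\text{ whenever }|i-j|_\infty\ge2 .
\end{equation}
It holds for all translation invariant kernels, and it follows from \eqref{eq:UJS}; see Lemma~\ref{lem:J3}.

\begin{theorem}[characterization]\label{thm:char}
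Let $r>0$ and $\tau=r^{2s}$. Assume \eqref{J1}, \eqref{J2}, and \eqref{J3} at scale $r$. The following are equivalent.
\begin{itemize}
\item[(i)] There are $n\in\N$ and $A\ge1$ such that
\begin{equation}\label{eq:chain}
m_r^{n+1}\le A\,m_r^n .
\end{equation}
\item[(ii)] For one coefficient $a$ as in \eqref{eq:a} there is $c$ such that \eqref{eq:H} holds for all $x_o$ and all nonnegative global weak solutions in $(0,\tau]\times\R^d$.
\item[(iii)] The same is true for every such coefficient, with a common constant.
\end{itemize}
If \textup{(i)} holds, put $w_r(x,y)=r^{-d}m_r^n(i,j)$ for $x\in rQ_i$ and $y\in rQ_j$. Then, for every $\theta\in(0,1)$, estimate \eqref{eq:main} holds with $w_r(x_o,y)$ in place of $h_\tau(x_o-y)$, and
\begin{equation}\label{eq:pw}
p_{\eta,t}(x,y)\asymp w_r(x,y)\qquad\text{whenever }\theta\tau\le t-\eta\le\tau .
\end{equation}
The constants in each assertion depend only on those in the assumed one and on $d,s,\lambda,\Lambda,\theta$. They do not depend on $r$.
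\end{theorem}

Condition \eqref{eq:chain} says that paths with $n$ long jumps already dominate those with more jumps. It may fail in the class \eqref{eq:LW}, \eqref{eq:UJS}.

\begin{theorem}[failure of the expected extension]\label{thm:counter}
Let $d\ge1$ and $s\in(0,1)$.
\begin{itemize}
\item[(a)] Let $K$ be a symmetric time-independent kernel satisfying \eqref{eq:LW}. Suppose that \eqref{eq:R} holds with one constant for all $\tau\in(0,1]$, all $x_o$ and all nonnegative global weak solutions. Then $K(x,y)\ge c^{-1}|x-y|^{-d-2s}$ a.e.\ for some $c>0$.
\item[(b)] There is a symmetric time-independent kernel that satisfies \eqref{eq:LW}, and \eqref{eq:UJS} for all $\varrho\le\frac{|x-y|}4$, for which \eqref{eq:H} fails at every $\tau>0$. This kernel also violates the conclusion of \textup{(a)}.
\end{itemize}
\end{theorem}

Example~\ref{ex:dyadic} shows that \eqref{eq:H} can also fail for a translation invariant operator with symbol comparable to $|\xi|^{2s}$. We make no claim about time-dependent kernels that are not comparable to a single $J$, or about kernels violating \eqref{J3}.

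\subsection{Strategy of the proof}

The key to Theorems~\ref{thm:main} and \ref{thm:hk} is the inequality between measures
\begin{equation}\label{eq:key}
\mu^{*(d+1)}\le c\,\mu^{*d}.
\end{equation}
Any $d+1$ jumps in $\R^d$ are linearly dependent. One of them can therefore be deleted, without changing their sum, by rescaling the others by factors of modulus at most $2$. For a stable measure such a rescaling costs only a constant. This gives \eqref{eq:key}, and then \eqref{eq:chain} with $n=2d+1$.

To prove Theorem~\ref{thm:char} we expand the solution operator in the number of long jumps. With or without \eqref{eq:chain}, this yields
\[
c_n^{-1}\,m_1^n(i,j)\le p_{0,1}(x,y)\le c_\eps\sum_{k\ge0}\eps^km_1^k(i,j),\qquad x\in Q_i,\ y\in Q_j,
\]
for every $n$ and every small $\eps$. Both directions of the equivalence follow from these bounds. To pass from $p$ to arbitrary solutions we use a weighted $L^1$ estimate. Its proof needs no local boundedness of solutions.

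Several ingredients are borrowed. The separation of long and short jumps goes back to Meyer \cite{Mey75}; see \cite{BGK09} for its use in heat kernel bounds. Lemma~\ref{lem:decay} is a variant of the energy decay estimate \cite[Proposition 4.2]{LiWe24}, in the spirit of \cite{BoGa89}. The idea of removing the waiting-time through a weighted $L^1$ estimate is also from \cite{LiWe24}. The lower bound in Lemma~\ref{lem:q} is Nash's argument \cite{Nas58,FaSt86}, which was adapted to jump kernels in \cite{BBCK09}.

\subsection{Further literature}

Harnack inequalities for local solutions are treated in \cite{CKW20,KaWe24}, and their weak form for singular kernels in \cite{KaSc14,DyKa20}. The recent work \cite{CDS26} lets the past and future cylinders touch, for local solutions and kernels with two-sided pointwise bounds. For global solutions to the fractional heat equation see \cite{BSV17}. Widder-type representation theorems are proved in \cite{LiWe25} under \eqref{eq:LW}, and in \cite{GQSV25} for a class of L\'evy operators that includes some anisotropic ones.

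Watanabe \cite{Wat07} estimated stable densities in terms of the dimension of $\sigma$ and found their order of decay for several types of spectral measures. The number of jumps needed to reach a set governs the tail asymptotics in \cite{FoSt20}. A convolution condition on the L\'evy density, similar to the case $n=1$ of \eqref{eq:chain}, appears in \cite{KaSz17}. We have not found \eqref{eq:key}, or the formula $h_1\asymp g$ for general $\sigma$, in the literature.

\subsection{Outline}

Section~\ref{sec:notation} introduces weak solutions. Section~\ref{sec:tools} contains the elementary tools, among them \eqref{eq:key}. Section~\ref{sec:L1} proves the weighted $L^1$ estimate, and Section~\ref{sec:fund} the bounds on the fundamental solution. The main results are proved in Section~\ref{sec:proofs}.

\section{Notation and weak solutions}\label{sec:notation}

Suprema and infima over space are essential ones. The constant $c$ may change from line to line. It depends on $d,s,\lambda,\Lambda$ and on the parameters named in the statement at hand. We write $f\asymp f'$ if $c^{-1}f\le f'\le cf$. We put $\xi_R(x)=1\wedge(2-|x|/R)_+$, and for $f\ge0$ we set $\bar f(i)=\int_{Q_i}f\d x$.

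The kernel $(x,E)\mapsto r^{2s}J(rx,rE)$ satisfies \eqref{J1} and \eqref{J2} with the same constants, and its matrix at scale $1$ is $m_r$. Replacing $u$ by $u(r^{2s}t,rx)$, we may thus always work at scale $r=1$. We write $m=m_1$. Note that $m^k\le m^{k+1}$, that $m^k(i,j)\ge1$ for $k\ge|i-j|_\infty$, and that the row sums of $m$ are at most $3^d+\Lambda$.

In this section and in Section~\ref{sec:L1} we assume \eqref{J1}, \eqref{J2}, and only
\begin{equation}\label{eq:aweak}
\lambda\chi_{\{|x-y|<1\}}\le a(t,x,y)=a(t,y,x)\le\Lambda .
\end{equation}
This allows us to apply the results to the operator with its long jumps removed. Set
\begin{gather*}
\cE^{(t)}(u,v)=\frac12\int_{\R^d}\int_{\R^d}(u(x)-u(y))(v(x)-v(y))\,a(t,x,y)J(x,\mathrm{d}y)\d x,\\
N_tf(x)=\int_{\{|x-y|\ge1\}}f(y)\,a(t,x,y)J(x,\mathrm{d}y),\qquad \kappa_t=N_t1\le\Lambda^2 .
\end{gather*}
The operator $N_t$ is symmetric and bounded on every $L^p(\R^d)$. The jumps with $|x-y|\ge1$ contribute $\int v(\kappa_tu-N_tu)\d x$ to $\cE^{(t)}(u,v)$. Letting $r\to\infty$ in \eqref{J2}, we obtain
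\begin{equation}\label{eq:Garding}
\cE^{(t)}(v,v)+\|v\|_{L^2}^2\asymp\|v\|^2_{H^s(\R^d)} .
\end{equation}

\begin{definition}[global solution]\label{def:sol}
Let $I$ be an interval. A function $u\in C(I;L^1_\loc(\R^d))\cap L^2_\loc(I;H^s_\loc(\R^d))$ is a global weak solution in $I\times\R^d$ if $N_t|u|\in L^1_\loc(I\times\R^d)$ and
\[
-\int_I\int_{\R^d}u\,\partial_t\phi\d x\d t+\int_I\cE^{(t)}(u,\phi)\d t=0
\]
for all smooth $\phi$ with compact support in the interior of $I\times\R^d$.
\end{definition}

No growth condition is imposed beyond what makes the integrals finite. Under \eqref{eq:LW}, the solutions of \cite[Definition 2.2]{LiWe24} belong to this class after modification on a null set of times. Their form $\cE^{(t)}$ lacks the factor $\frac12$, which only changes $a$ to $2a$.

Locally, $\partial_tu\in L^2(H^{-s})+L^1$. Hence the usual mollification in time gives
\begin{equation}\label{eq:chainrule}
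\int_{\R^d}\Phi(u)\varphi\d x\,\Big|_{t_1}^{t_2}=-\int_{t_1}^{t_2}\cE^{(t)}\big(u,\Phi'(u)\varphi\big)\d t,\qquad t_1<t_2\text{ in }I,
\end{equation}
whenever $\varphi=\varphi(x)$ is Lipschitz with compact support and $\Phi'$ is bounded and Lipschitz on an interval containing the range of $u$. Indeed, the mollified test functions are bounded in $L^\infty\cap L^2(H^s)$ and converge a.e.\ along a subsequence, while the two parts of $\partial_tu$ converge strongly.

We also use the standard theory of the Cauchy problem. By \eqref{eq:Garding} and Lions' theorem \cite[Chapter XVIII]{DaLi92}, each $f\in L^2(\R^d)$ is the datum at time $\eta$ of a unique solution
\[
t\mapsto P_{\eta,t}f\quad\text{in}\quad C([\eta,\infty);L^2(\R^d))\cap L^2_\loc([\eta,\infty);H^s(\R^d)).
\]
It is a global weak solution, and $P_{t',t}P_{\eta,t'}=P_{\eta,t}$. The adjoint $P_{\eta,t}^*$ is the solution operator for the time-reversed coefficient, so all estimates apply to it as well. Testing with truncations shows that $P_{\eta,t}$ preserves positivity and contracts $L^\infty$. By duality it contracts $L^1$. Nash's inequality $\|v\|_{2}^{2+4s/d}\le c[v]_{H^s}^2\|v\|_1^{4s/d}$ and \eqref{eq:Garding} give $\|P_{\eta,t}\|_{L^1\to L^2}\le c(t-\eta)^{-d/4s}$ for $t-\eta\le1$. By duality again, $P_{\eta,t}$ has a kernel, the fundamental solution, and
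\begin{equation}\label{eq:ondiag}
0\le p_{\eta,t}(x,y)\le c\,(t-\eta)^{-\frac d{2s}}\qquad\text{for }0<t-\eta\le1 .
\end{equation}
We use this kernel to define $P_{\eta,t}f$ for every measurable $f\ge0$.

\section{Elementary tools}\label{sec:tools}

\subsection{Algebraic estimates}

\begin{lemma}
Let $\alpha,\beta>0$, $\zeta_1,\zeta_2\ge0$ and $\eps\in(0,1)$. Then
\begin{align}
(\beta-\alpha)\Big(\frac{\zeta_1^2}{\alpha^\eps}-\frac{\zeta_2^2}{\beta^\eps}\Big)&\ge\frac\eps2(\zeta_1\wedge\zeta_2)^2\frac{(\beta-\alpha)^2}{(\alpha\vee\beta)^{1+\eps}}-\frac3\eps(\zeta_1-\zeta_2)^2(\alpha\vee\beta)^{1-\eps},\label{eq:alg1}\\
(\beta-\alpha)\Big(\frac{\zeta_1^2}{\alpha}-\frac{\zeta_2^2}{\beta}\Big)&\ge\frac12\zeta_1\zeta_2\Big(\log\frac\beta\alpha\Big)^2-2(\zeta_1-\zeta_2)^2 .\label{eq:alg2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:alg1} we may assume $\alpha\le\beta$. The left-hand side equals
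\[
\zeta_1^2(\beta-\alpha)(\alpha^{-\eps}-\beta^{-\eps})+(\beta-\alpha)\beta^{-\eps}(\zeta_1^2-\zeta_2^2).
\]
Now use $\alpha^{-\eps}-\beta^{-\eps}\ge\eps(\beta-\alpha)\beta^{-1-\eps}$, the bound $\zeta_2^2-\zeta_1^2\le2\zeta_1|\zeta_1-\zeta_2|+(\zeta_1-\zeta_2)^2$, and Young's inequality.

For \eqref{eq:alg2} we may assume $\zeta_1\zeta_2>0$. With $z=\frac{\zeta_1\beta}{\zeta_2\alpha}$, the left-hand side is $\zeta_1\zeta_2(z+z^{-1}-2)-(\zeta_1-\zeta_2)^2$. We have
\[
z+z^{-1}-2\ge(\log z)^2\ge\tfrac12\big(\log\tfrac\beta\alpha\big)^2-\big(\log\tfrac{\zeta_1}{\zeta_2}\big)^2 .
\]
The first of these inequalities, applied to $\zeta_1/\zeta_2$, gives $\zeta_1\zeta_2(\log\frac{\zeta_1}{\zeta_2})^2\le(\zeta_1-\zeta_2)^2$. The claim follows.
\end{proof}

\subsection{A convolution estimate}

\begin{proposition}\label{prop:key}
The measure $\mu$ in \eqref{eq:mu} satisfies
\[
\mu^{*(d+1)}\le(d+1)\,2^{d(1+2s)}s^{-1}\sigma(\Sph)\,\mu^{*d}.
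\]
\end{proposition}

\begin{proof}
Put $f(\rho)=(1+|\rho|)^{-1-2s}$, so that $\int_\R f=1/s$. Fix $\omega_0,\dots,\omega_d\in\Sph$ and a nontrivial relation $\sum_ib_i\omega_i=0$. For each $j$ with $b_j\ne0$ let
\[
E_j=\big\{\rho\in\R^{d+1}:\ |\rho_j/b_j|\le|\rho_i/b_i|\text{ whenever }b_i\ne0\big\}.
\]
These sets cover $\R^{d+1}$. On $E_j$ define $\rho_i'=\rho_i-b_i\rho_j/b_j$ for $i\ne j$. Then
\[
\sum_{i=0}^d\rho_i\omega_i=\sum_{i\ne j}\rho_i'\omega_i,\qquad|\rho_i'|\le2|\rho_i|,\qquad f(\rho_i)\le2^{1+2s}f(\rho_i').
\]
The map $\rho\mapsto(\rho_j,(\rho'_i)_{i\ne j})$ preserves Lebesgue measure. We change variables, integrate out $\rho_j$ and sum over $j$. For every Borel function $\Phi\ge0$ this gives
\[
\int_{\R^{d+1}}\Phi\Big(\sum_i\rho_i\omega_i\Big)\prod_if(\rho_i)\d\rho\le\frac{2^{d(1+2s)}}s\sum_{j=0}^d\int_{\R^d}\Phi\Big(\sum_{i\ne j}\rho_i'\omega_i\Big)\prod_{i\ne j}f(\rho_i')\d\rho' .
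\]
This inequality no longer involves the $b_i$. Integrate it with respect to $\sigma^{\otimes(d+1)}$.
\end{proof}

\subsection{Verifying the assumptions}

\begin{lemma}\label{lem:J3}
Assume \eqref{J1}. After enlarging $\Lambda$, condition \eqref{J3} holds in each of the following cases.
\begin{itemize}
\item[(a)] $J$ is translation invariant. Then \eqref{J3} holds for every $x$, uniformly in $r$.
\item[(b)] $J$ has a density satisfying \eqref{eq:UJS}. The constant is uniform for $r\le1$. It is uniform for all $r$ if \eqref{eq:UJS} holds for all $\varrho\le\frac{|x-y|}4$.
\end{itemize}
\end{lemma}

\begin{proof}
If $|i-j|_\infty=2$, then $m_r^2(i,j)\ge1$ and \eqref{J1} suffices. Let $|i-j|_\infty\ge3$ and $x\in rQ_i$.

In case (a), for each $x'\in rQ_i$ the set $rQ_j+x'-x$ is covered by the cubes $rQ_{j'}$ with $|j'-j|_\infty\le1$. Averaging over $x'$ gives $r^{2s}J(x,rQ_j)\le\sum_{j'}m_r(i,j')\le m_r^2(i,j)$.

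In case (b), apply \eqref{eq:UJS} with some admissible $\varrho\le r/4$ and integrate over $y\in rQ_j$. We obtain
\[
r^{2s}J(x,rQ_j)\le c\,(r/\varrho)^d\sum_{|i'-i|_\infty\le1}m_r(i',j)\le c\,(r/\varrho)^d\,m_r^2(i,j).
\]
Take $\varrho=r/4$ when this is allowed, and $\varrho=1/4$ otherwise.
\end{proof}

\begin{proposition}\label{prop:stable}
Assume \eqref{eq:stable}. Then \eqref{J1}, \eqref{J2} and \eqref{J3} hold with constants depending only on $d,s,\lambda,\Lambda$. Moreover, $g(x)\ge c^{-1}(1+|x|)^{-d(1+2s)}$, and
\begin{equation}\label{eq:greg}
g(x+z)\le c(R)\,g(x)\qquad\text{for }|z|\le R .
\end{equation}
Finally, $m^{2d+2}\le c\,m^{2d+1}$ and $m^{2d+1}(i,j)\asymp g(i-j)$.
\end{proposition}

\begin{proof}
Condition \eqref{J1} is a direct computation, and \eqref{J3} follows from Lemma~\ref{lem:J3}. Since $\psi(\xi)\asymp|\xi|^{2s}$, Plancherel's theorem gives the second inequality in \eqref{J2}.

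\emph{Step 1: Independent directions.} Expanding the determinants, we find
\[
\int\det(\omega_1,\dots,\omega_d)^2\d\sigma^{\otimes d}=d!\,\det\int\omega\otimes\omega\,\sigma(\mathrm{d}\omega)\ge\lambda^d .
\]
Let $\delta^2=\frac12(\lambda/\Lambda)^d$ and $\Theta=\{|\det(\omega_1,\dots,\omega_d)|\ge\delta\}$. As $|\det|\le1$, we have $\sigma^{\otimes d}(\Theta)\ge\lambda^d/2$. For a tuple in $\Theta$, the coordinates $z=\sum_k\rho_k\omega_k$ satisfy $|\rho|_\infty\le|z|/\delta$ by Cramer's rule, and $\mathrm{d}z\le\mathrm{d}\rho$. Hence
\[
\mu^{*d}(\mathrm{d}z)\ge c^{-1}(1+|z|)^{-d(1+2s)}\d z,
\]
which gives the lower bound for $g$.

The same coordinates give the first inequality in \eqref{J2}, by a chaining argument as in \cite{DyKa20}. If $x,x+z\in B_r(x_o)$, the points $x_k=x+\sum_{l\le k}\rho_l\omega_l$ lie in $B'=B_{(1+2d/\delta)r}(x_o)$. We have $(v(x+z)-v(x))^2\le d\sum_k(v(x_k)-v(x_{k-1}))^2$ and $|z|^{-d-2s}\le c|\rho|_\infty^{-d-2s}$. In the $k$-th term substitute $y=x_{k-1}$ and integrate out the $\rho_l$ with $l\ne k$. This yields
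\[
[v]^2_{H^s(B_r(x_o))}\le c\sum_{k=1}^d\int_{B'}\int_\R\chi_{B'}(y+\rho\omega_k)\,(v(y+\rho\omega_k)-v(y))^2\frac{\d\rho}{|\rho|^{1+2s}}\d y .
\]
Averaging over $\Theta$ bounds the right-hand side by $c\,\cE_{B'}(v)$.

\emph{Step 2: The weight.} The function $g=\mu^{*d}*\chi_{B_1}$ is even and bounded, and $\mu*g\le cg$ by Proposition~\ref{prop:key}. By Step 1, $\chi_{B_{R+1}}\le c(R)g$. So for $|z|\le R$,
\[
g(x+z)\le(\mu^{*d}*\chi_{B_{R+1}})(x)\le c(R)\,(\mu^{*d}*g)(x)\le c(R)\,g(x).
\]
This is \eqref{eq:greg}. Since $\nu\le2^{1+2s}\mu$ outside $B_1$, we obtain
\[
\sum_jm(i,j)g(j)\le cg(i)+c\int_{Q_i}(\mu*g)(x)\d x\le cg(i).
\]
Iterating, and using $g(0)\ge c^{-1}$, we get $m^{2d+2}(i,0)\le cg(i)$.

Conversely, $\mu$ is finite and $\mu\le\nu$. Thus \eqref{J3} gives $\mu(Q_j-x)\le c\,m^2(i,j)$ for all $i,j$ and all $x\in Q_i$. By induction, $\mu^{*d}(Q_j-x)\le c\,m^{2d}(i,j)$. The ball $B_1$ is covered by the cubes $Q_j$ with $|j|_\infty\le1$, so $g(i)\le c\,m^{2d+1}(i,0)$. Altogether,
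\[
m^{2d+1}(i,0)\le m^{2d+2}(i,0)\le cg(i)\le c\,m^{2d+1}(i,0).
\]
As $m(i,j)$ depends only on $i-j$, the proof is complete.
\end{proof}

\section{Some estimates for nonnegative solutions}\label{sec:L1}

Recall that in this section the coefficient need only satisfy \eqref{eq:aweak}.

\subsection{An energy decay estimate}

\begin{lemma}\label{lem:decay}
There is $\gamma=\gamma(d,s)\in(0,1)$ with the following property. If $u\ge0$ is a global weak solution in $[t_1,t_2]\times\R^d$, $t_2-t_1\le1$ and $x_o\in\R^d$, then
\begin{multline*}
\int_{t_1}^{t_2}\int_{B_1(x_o)}\int_{\{|x-y|<1\}}|u(x)-u(y)|\,|x-y|\,J(x,\mathrm{d}y)\d x\d t\\
\le c\,(t_2-t_1)^\gamma\bigg(\int_{B_6(x_o)}u(t_2)\d x+\int_{t_1}^{t_2}\int_{B_6(x_o)}u\d x\d t\bigg).
\end{multline*}
\end{lemma}

\begin{proof}
Let $x_o=0$. By homogeneity it suffices to bound the left-hand side by $c(t_2-t_1)^\gamma$ when the bracket is at most $1$. Fix $\eps\in(0,1)$ such that $q:=(1-\eps)(1+\frac{2s}d)>1+\eps$. Put $v=1+u$ and $\zeta=1\wedge(5-|x|)_+$.

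Apply \eqref{eq:chainrule} on $[t,t_2]$ with $\Phi'(u)=v^{-\eps}$ and $\varphi=\zeta^2$. The long jumps contribute
\[
\int\zeta^2v^{-\eps}(N_tv-\kappa_tv)\d x\ge-c\int_{B_5}v^{1-\eps}\d x
\]
to $-\cE^{(t)}(u,v^{-\eps}\zeta^2)$. For the short jumps we use \eqref{eq:alg1} and \eqref{J1}. Since $v^{1-\eps}\le1+u$, we obtain
\begin{equation}\label{eq:cacc}
\sup_{[t_1,t_2]}\int_{B_4}v^{1-\eps}\d x+D\le c\int_{B_6}v^{1-\eps}(t_2)\d x+c\int_{t_1}^{t_2}\int_{B_6}v^{1-\eps}\d x\d t\le c,
\end{equation}
where
\[
D=\int_{t_1}^{t_2}\int_{B_4}\int_{B_4\cap B_1(x)}\frac{(v(x)-v(y))^2}{(v(x)\vee v(y))^{1+\eps}}J(x,\mathrm{d}y)\d x\d t .
\]
Let $V=v^{(1-\eps)/2}$. The integrand of $D$ dominates $(V(x)-V(y))^2$. Let $\tilde\zeta=1\wedge(3-|x|)_+$. By \eqref{eq:cacc}, \eqref{J1} and \eqref{eq:Garding} for the coefficient $\chi_{\{|x-y|<1\}}$, the function $\tilde\zeta V$ has norm at most $c$ in $L^\infty(L^2)\cap L^2(H^s)$. The Gagliardo--Nirenberg inequality $\|f\|_{2+4s/d}^{2+4s/d}\le c[f]^2_{H^s}\|f\|_2^{4s/d}$ then gives
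\[
\int_{t_1}^{t_2}\int_{B_2}v^q\d x\d t\le c .
\]
By the Cauchy--Schwarz inequality, the symmetry of $J$, \eqref{J1} and H\"older's inequality, the quantity to be estimated is at most
\[
c\,D^{\frac12}\bigg(\int_{t_1}^{t_2}\int_{B_2}v^{1+\eps}\d x\d t\bigg)^{\frac12}\le c\,(t_2-t_1)^{\frac12(1-\frac{1+\eps}q)}.\qedhere
\]
\end{proof}

\subsection{A weighted $L^1$ estimate}

We call a measurable function $w:\R^d\to(0,\infty)$ an \emph{$A$-weight} if it is bounded and
\[
w(x)\le Aw(y)\quad\text{for }|x-y|\le1,\qquad N_tw\le Aw\quad\text{a.e., for all }t .
\]

\begin{proposition}\label{prop:L1}
Let $w$ be an $A$-weight and let $u\ge0$ be a global weak solution in $I\times\R^d$, where $I$ is compact and $|I|\le1$. If $F(t)=\int u(t)w\d x$ is bounded on $I$, then
\[
\sup_IF\le c(A)\inf_IF .
\]
\end{proposition}

\begin{proof}
Convolving $w$ with a fixed bump function changes it at most by a factor $c(A)$. We may therefore assume in addition that $|\nabla w|\le cw$. Then, for $R\ge1$ and $|x-y|<1$,
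\[
|(w\xi_R)(x)-(w\xi_R)(y)|\le cw(x)|x-y| .
\]
Apply \eqref{eq:chainrule} with $\Phi(u)=u$ and $\varphi=w\xi_R$. By the symmetry of $N_t$, the long jumps contribute at most $\int u\,(N_tw+\kappa_tw)\d x\le cF(t)$ in absolute value. For the short jumps, multiply the estimate of Lemma~\ref{lem:decay} by $w(x_o)$ and integrate over $x_o\in\R^d$. Neither bound depends on $R$. Letting $R\to\infty$, we find
\[
|F(t_2)-F(t_1)|\le c\,(t_2-t_1)^\gamma\sup_{[t_1,t_2]}F\qquad\text{for }t_1<t_2\text{ in }I .
\]
Hence $\sup F\le2\inf F$ on every subinterval of length at most $(2c)^{-1/\gamma}$. A bounded number of these cover $I$.
\end{proof}

\subsection{Representation of solutions}

\begin{lemma}\label{lem:rep}
Let $u\ge0$ be a global weak solution in $[\eta,t]\times\R^d$, where $t-\eta\le1$. Then $u(t)\ge P_{\eta,t}u(\eta)$. Equality holds if $\int uw\d x$ is bounded on $[\eta,t]$ for some $A$-weight $w$.
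\end{lemma}

\begin{proof}
Put $f_k=(u(\eta)\wedge k)\chi_{B_k}$ and $z=P_{\eta,\cdot}f_k-u$. Then $z$ is a global weak solution with $z_+(\eta)=0$ and $z_+\le P_{\eta,\cdot}f_k\le k$. Considering the signs of $z(x)$ and $z(y)$, one checks that
\[
(z(x)-z(y))\big((z_+\xi_R^2)(x)-(z_+\xi_R^2)(y)\big)\ge-z_+(x)z_+(y)(\xi_R(x)-\xi_R(y))^2 .
\]
So \eqref{eq:chainrule} and \eqref{J1} give
\[
\int_{\R^d}z_+^2(t')\,\xi_R^2\d x\le cR^{-2s}\|f_k\|_{L^2}^2\qquad\text{for }t'\in[\eta,t].
\]
Letting $R\to\infty$ shows that $u_k:=u-P_{\eta,\cdot}f_k\ge0$. The first claim follows as $k\to\infty$.

Under the additional assumption, Proposition~\ref{prop:L1} applies to $u_k$. It yields
\[
\int u_k(t)w\d x\le c\int(u(\eta)-f_k)w\d x,
\]
and the right-hand side tends to $0$.
\end{proof}

\section{The fundamental solution and its properties}\label{sec:fund}

From now on $a$ satisfies \eqref{eq:a}. In this section we assume \eqref{J1} and \eqref{J2}.

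\subsection{Short jumps}

Let $S_{\eta,t}$ be the solution operator for the coefficient $a\chi_{\{|x-y|<1\}}$, and let $q_{\eta,t}$ be its kernel.

\begin{lemma}\label{lem:q}
Let $0<t-\eta\le1$.
\begin{itemize}
\item[(a)] If $w>0$ is bounded and $w(x)\le Aw(y)$ for $|x-y|\le1$, then $S_{\eta,t}w\asymp w\asymp S_{\eta,t}^*w$, with constants depending on $A$.
\item[(b)] For every $M\ge1$ we have $q_{\eta,t}(x,y)\le c(M)(t-\eta)^{-\frac d{2s}}e^{-M|x-y|}$ a.e.
\item[(c)] If $t-\eta\ge\theta>0$, then $q_{\eta,t}(x,y)\ge c(\theta,R)^{-1}$ for a.e.\ $(x,y)$ with $|x-y|\le R$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) There are no long jumps, so $w$ is an $A$-weight. Proposition~\ref{prop:L1} gives $\int wS_{\eta,t}f\d x\asymp\int wf\d x$ for all nonnegative $f\in L^1\cap L^2$. This means $S^*_{\eta,t}w\asymp w$. Reversing time gives the other claim.

(b) Part (a) with $w=e^{-3M|\cdot-j|}$ gives $S_{\eta,t}\chi_{Q_j}\le ce^{-3M|\cdot-j|}$. Summing over $j$, we get
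\[
\int_{\R^d}q_{\eta,t}(x,z)\,e^{2M|x-z|}\d z\le c\qquad\text{for a.e.\ }x,
\]
and the same bound for the adjoint kernel. Let $t'=\frac{\eta+t}2$ and write $q_{\eta,t}(x,y)=\int q_{t',t}(x,z)q_{\eta,t'}(z,y)\d z$. Use $e^{M|x-y|}\le e^{2M|x-z|}+e^{2M|z-y|}$. In each of the two resulting terms, bound the factor without exponential weight by \eqref{eq:ondiag}.

(c) We may assume $\eta=0$ and $t=2\tau$. By translation it suffices to consider $x,y\in B_R$. Let $\phi^2=c_de^{-2|x|}$ be normalized to have integral $1$. Let $f\ge0$ be a bounded probability density supported in $B_R$, and put $v(t')=S_{0,t'}f$. We claim that
\begin{equation}\label{eq:logclaim}
\int_{\R^d}\phi^2\log v(\tau)\d x\ge-c .
\end{equation}
On $[\frac\tau2,\tau]$ we have $v\le c$ by \eqref{eq:ondiag}, and $\int v\phi^2\d x\ge c^{-1}$ by (a). So there is $c_1>0$, depending only on the data, $\theta$ and $R$, such that
\begin{equation}\label{eq:mass}
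\int_{\{v(t')\ge c_1\}}\phi^2\d x\ge c_1\qquad\text{for }t'\in[\tfrac\tau2,\tau].
\end{equation}
For $\delta\in(0,1)$ put $\ell=\log(v+\delta)$ and $G=\int\ell\phi^2\d x$. We test the equation with $\phi^2/(v+\delta)\in L^2(H^s)$ and use \eqref{eq:alg2} and \eqref{J1}. This shows that $G$ is absolutely continuous and
\[
G'\ge c^{-1}D-c,\qquad D=\iint_{\{|x-y|<1\}}\phi(x)\phi(y)(\ell(x)-\ell(y))^2J(x,\mathrm{d}y)\d x .
\]
Let $\varrho=1/(2\Lambda)$, and let $\ell_z$ be the mean of $\ell$ over $B_\varrho(z)$. By \eqref{J2},
\[
\int_{B_\varrho(z)}|\ell-\ell_z|\d x\le c\,\cE_{B_{1/2}(z)}(\ell)^{\frac12}\le ce^{|z|}D^{\frac12}.
\]
Joining $0$ to $z$ by overlapping balls along a segment, we get $\int_{B_\varrho(z)}|\ell-\ell_0|\d x\le c(1+|z|)e^{|z|}D^{1/2}$. Multiply by $e^{-2|z|}$ and integrate in $z$. This gives $\int|\ell-\ell_0|\phi^2\d x\le cD^{1/2}$, and hence
\[
\int|\ell-G|\phi^2\d x\le cD^{\frac12}.
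\]
Put $H=\log c_1-G$. By \eqref{eq:mass}, the left-hand side is at least $c_1H_+$. Therefore $H'\le c-c^{-1}H_+^2$ on $[\frac\tau2,\tau]$. Comparison with a large multiple of $1+(t'-\frac\tau2)^{-1}$ gives $H(\tau)\le c$, independently of $\delta$. Letting $\delta\to0$ proves \eqref{eq:logclaim}.

The same bound holds for $\tilde v=S^*_{\tau,2\tau}\tilde f$, where $\tilde f$ is another such density. By Jensen's inequality,
\[
\int\tilde f\,S_{0,2\tau}f\d x=\int v(\tau)\tilde v\d x\ge c^{-1}\exp\int\phi^2\big(\log v(\tau)+\log\tilde v\big)\d x\ge c^{-1}.
\]
Since $f$ and $\tilde f$ are arbitrary, (c) follows.
\end{proof}

\subsection{Long jumps}

Put $\bar\kappa=\Lambda^2+1$ and $M_t=N_t+(\bar\kappa-\kappa_t)$. This operator is symmetric and bounded on every $L^p$. For $f\ge0$ it satisfies
\[
N_tf+f\le M_tf\le N_tf+\bar\kappa f .
\]
The function $U(t)=e^{\bar\kappa(t-\eta)}P_{\eta,t}f$ solves the equation with short jumps only and with source term $M_tU$. Iterating Duhamel's formula, we obtain the expansion
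\begin{equation}\label{eq:Dyson}
e^{\bar\kappa(t-\eta)}P_{\eta,t}f=\sum_{k=0}^\infty\int_{\eta<t_1<\dots<t_k<t}S_{t_k,t}M_{t_k}S_{t_{k-1},t_k}\cdots M_{t_1}S_{\eta,t_1}f\d t_1\cdots\mathrm{d}t_k .
\end{equation}
It converges in $L^2$, and all its factors preserve positivity.

\begin{lemma}\label{lem:weight}
Assume \eqref{J3} at scale $1$. Let $W:\Z^d\to[0,\infty)$ be bounded, with $W\not\equiv0$ and $mW\le AW$. Then $w=\sum_iW(i)\chi_{Q_i}$ is a $\Lambda^2A^2$-weight.
\end{lemma}

\begin{proof}
If $|i-j|_\infty\le1$, then $W(j)\le(mW)(i)\le AW(i)$. In particular $A\ge1$ and $W>0$, and the first condition on a weight holds. By \eqref{J3} and \eqref{J1} we have $J(x,Q_j\setminus B_1(x))\le\Lambda m^2(i,j)$ for all $j$ and a.e.\ $x\in Q_i$. Hence $N_tw\le\Lambda^2(m^2W)(i)\le\Lambda^2A^2w$ on $Q_i$.
\end{proof}

For $0<\eps\le\eps_o:=\frac12(3^d+\Lambda)^{-1}$ define $\Gamma_\eps=\sum_{k\ge0}\eps^km^k$. This matrix is symmetric, its entries are at most $2$, and
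\begin{equation}\label{eq:Gamma}
m\,\Gamma_\eps\le\eps^{-1}\Gamma_\eps,\qquad\Gamma_\eps(i,j)\ge\eps^{|i-j|_\infty}.
\end{equation}

\begin{proposition}\label{prop:twosided}
Assume \eqref{J3} at scale $1$. Let $0<\theta\le t-\eta\le1$, let $n\ge0$ be an integer, and let $\eps\in(0,\eps_o]$. Then, for all $i,j$ and a.e.\ $(x,y)\in Q_i\times Q_j$,
\[
c(n,\theta)^{-1}\,m^n(i,j)\le p_{\eta,t}(x,y)\le c(\eps,\theta)\,\Gamma_\eps(i,j).
\]
\end{proposition}

\begin{proof}
Let $f\ge0$ be a nonzero function in $L^1\cap L^2$. We must bound $P_{\eta,t}f$ on $Q_i$ from below by $c^{-1}(m^n\bar f)(i)$ and from above by $c(\Gamma_\eps\bar f)(i)$.

\emph{Lower bound.} In \eqref{eq:Dyson} keep only the term $k=n$, and only those times for which all $n+1$ gaps are at least $\theta/(2n+2)$. They form a set of measure at least $(\theta/2)^n/n!$. By Lemma~\ref{lem:q}(c), each factor $S$ then satisfies
\[
Sf\ge c^{-1}\sum_{|j-i|_\infty\le1}\bar f(j)\qquad\text{on }Q_i .
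\]
Since $M_t\ge N_t+1$ on nonnegative functions, it follows that
\[
\overline{M_tSf}(i)\ge c^{-1}\sum_{|j-i|_\infty\le1}\bar f(j)+c^{-1}\lambda\sum_{|j-i|_\infty\ge2}m(i,j)\bar f(j)\ge c^{-1}(m\bar f)(i).
\]
Apply this $n$ times, and then use the pointwise bound for the last factor $S$.

\emph{Upper bound.} Consider a function $w$ as in Lemma~\ref{lem:weight} with $A=1/\eps$. By that lemma and Lemma~\ref{lem:q}(a), each of the operators $S$, $S^*$, $M_t$ maps $w$ to a function bounded by $C_\eps w$, where $C_\eps\ge1$ does not depend on $w$. By \eqref{eq:Gamma}, this applies when $W=\Gamma_\eps(i,\cdot)$ and when $W=\Gamma_\eps\bar f$. Call the corresponding functions $w_i$ and $w_f$.

In the $k$-th term of \eqref{eq:Dyson}, one of the $k+1$ gaps is at least $\theta/(k+1)$. Write the product as $T_1ST_2$, where $S$ belongs to this gap and $T_1,T_2$ have $k_1,k_2$ factors, with $k_1+k_2=2k$. By Lemma~\ref{lem:q}(b) with $e^{-M}\le\eps$, and by \eqref{eq:Gamma}, we have on $Q_i$
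\[
ST_2f\le c\,(k+1)^{\frac d{2s}}\int w_i\,T_2f\d y=c\,(k+1)^{\frac d{2s}}\int f\,T_2^*w_i\d y\le c\,(k+1)^{\frac d{2s}}C_\eps^{k_2}(\Gamma_\eps\bar f)(i).
\]
That is, $ST_2f\le c(k+1)^{d/2s}C_\eps^{k_2}w_f$. Applying $T_1$ costs a further factor $C_\eps^{k_1}$. Therefore
\[
P_{\eta,t}f\le c\sum_{k\ge0}\frac{(k+1)^{d/2s}C_\eps^{2k}}{k!}\,w_f\le c\,w_f .\qedhere
\]
\end{proof}

\section{Time-insensitive Harnack estimates}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:char}}

By scaling we assume $r=\tau=1$. Clearly (iii) implies (ii).

\emph{Condition \textup{(i)} implies \textup{(iii)} and the additional claims.} From \eqref{eq:chain} we get $m^k\le A^km^n$ for all $k\ge0$. Hence $\Gamma_\eps\le2m^n$ for $\eps=\eps_o\wedge\frac1{2A}$, and Proposition~\ref{prop:twosided} gives \eqref{eq:pw}.

Let $u\ge0$ be a global weak solution in $(0,1]\times\R^d$, and put
\[
F_i(t)=\sum_jm^n(i,j)\int_{Q_j}u(t)\d y .
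\]
By \eqref{eq:chain} and Lemma~\ref{lem:weight}, this is the integral of $u(t)$ against a $\Lambda^2A^2$-weight. The first part of Lemma~\ref{lem:rep} and the lower bound in Proposition~\ref{prop:twosided} show that
\[
F_i(t)\le c(\delta)\int_{Q_i}u(1)\d x<\infty\qquad\text{for }0<t\le1-\delta .
\]
So Proposition~\ref{prop:L1} applies on compact subintervals of $(0,1)$, with a constant that does not depend on the subinterval. Thus $F_i$ is bounded on $(0,1)$. By Fatou's lemma, $F_i(1)$ is finite as well. Another application of Proposition~\ref{prop:L1} gives
\[
F_i(t)\asymp F_i(t')\qquad\text{for all }t,t'\in(0,1].
\]
Lemma~\ref{lem:rep} now yields $u(t)=P_{\theta/2,t}\,u(\theta/2)$ for $t\in[\theta,1]$. By \eqref{eq:pw} with $\theta/2$ in place of $\theta$,
\[
u(t,x)\asymp F_i(\theta/2)\asymp F_i(t_o)\qquad\text{for }t\in[\theta,1],\ t_o\in(0,1]\text{ and a.e.\ }x\in Q_i .
\]
If $x_o\in Q_{i_o}$ and $Q_i$ meets $B_1(x_o)$, then $|i-i_o|_\infty\le1$. Hence $m^n(i,\cdot)\le m^{n+1}(i_o,\cdot)\le Am^n(i_o,\cdot)$, and likewise with $i$ and $i_o$ exchanged. So $F_i\asymp F_{i_o}$. This proves \eqref{eq:main} with the weight $w_1$, and in particular (iii).

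\emph{Condition \textup{(ii)} implies \textup{(i)}.} Fix $j$, and let $u(t)=P_{0,t}\chi_{Q_j}$ and $W=\overline{u(1)}$. Split each $Q_i$ into sets of diameter less than $1$ and apply \eqref{eq:H} on each of them. This gives $W\le c\,\overline{u(4/5)}$. On the other hand, $u(1)=P_{4/5,1}u(4/5)$, so Proposition~\ref{prop:twosided} with $n=1$ gives $W\ge c^{-1}m\,\overline{u(4/5)}$. Hence
\[
mW\le A_oW
\]
with $A_o\ge1$ independent of $j$. Proposition~\ref{prop:twosided} with $n=0$ shows that $W(j)\ge c^{-1}$. Therefore
\begin{equation}\label{eq:mkW}
m^k(i,j)\le cA_o^k\,W(i)\qquad\text{for all }k\ge0\text{ and }i\in\Z^d .
\end{equation}
Take $\eps=\eps_o\wedge\frac1{2A_o}$ in the upper bound of Proposition~\ref{prop:twosided}, and split the series $\Gamma_\eps$ after the $n$-th power. By \eqref{eq:mkW},
\[
W(i)\le c\sum_{k\ge0}\eps^km^k(i,j)\le c\,m^n(i,j)+c\,2^{-n}W(i),
\]
where $c$ does not depend on $n$, $i$ or $j$. Fix $n$ so large that the last term can be absorbed. Then \eqref{eq:mkW} with $k=n+1$ gives $m^{n+1}(i,j)\le cW(i)\le c\,m^n(i,j)$. \qed

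\medskip

The second part of the proof used \eqref{eq:H} only for the functions $P_{0,t}\chi_{Q_j}$. The counterexamples below therefore concern bounded solutions of finite energy.

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:hk} and of Corollary~\ref{cor:global}}

A stable kernel is invariant under the scaling of Section~\ref{sec:notation}. By Proposition~\ref{prop:stable}, Theorem~\ref{thm:char} applies at every scale, with $n=2d+1$ and
\[
w_r(x,y)\asymp r^{-d}g\big((x-y)/r\big).
\]
For $a\equiv1$, the Fourier transform shows that $p_{\eta,\eta+t}(x,y)=h_t(x-y)$. So \eqref{eq:pw} gives $h_t(x)\asymp t^{-d/2s}g(t^{-1/2s}x)$ for a.e.\ $x$. This extends to all $x$ by \eqref{eq:greg} and the continuity of $h_t$. For general $a$, estimate \eqref{eq:pw} is now Theorem~\ref{thm:hk}, and the version of \eqref{eq:main} in Theorem~\ref{thm:char} is Theorem~\ref{thm:main}.

For the corollary, note that $h_\tau(x+z)\asymp h_\tau(x)$ for $|z|\le2\tau^{1/2s}$, by \eqref{eq:greg}. Use Theorem~\ref{thm:main} first at scale $\tau$ with $t_o=t$, and then at scale $t$. For a.e.\ $x,y$ we obtain
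\begin{align*}
u(\tau,y)&\ge c^{-1}\int_{\R^d}h_\tau(y-z)u(t,z)\d z\\
&\ge c^{-1}h_\tau(x-y)\int_{B_{t^{1/2s}}(x)}u(t,z)\d z\ge c^{-1}h_\tau(x-y)\,t^{\frac d{2s}}u(t,x).
\end{align*}
To see the optimality, let $u=P_{0,\cdot}f$, where $f$ is the uniform probability density on a ball $B$ of radius $t^{1/2s}$. By Theorem~\ref{thm:hk}, $u(t,x)\asymp t^{-d/2s}$ and $u(\tau,y)\asymp h_\tau(x-y)$ for a.e.\ $x\in B$ and $y\in\R^d$. \qed

\subsection{Failure of time-insensitive Harnack estimates}

Since $m_r^k(i,j)\ge1$ for large $k$, condition \eqref{eq:chain} has the following consequence:
\begin{equation}\label{eq:positive}
m_r^n(i,j)>0\qquad\text{for all }i,j\in\Z^d .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
(a) Let $f,\tilde f\in C_c^\infty(\R^d)$ be nonnegative with disjoint supports, and let $u(t)=P_{0,t}f$. The operator is self-adjoint and independent of time, so $u(t)\to f$ in $H^s(\R^d)$ as $t\to0$. Hence
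\[
\frac1\tau\int\tilde f\,u(\tau)\d x=-\frac1\tau\int_0^\tau\cE^{(t)}(u(t),\tilde f)\d t\longrightarrow\iint\tilde f(x)f(y)K(x,y)\d y\d x .
\]
By \eqref{eq:R}, the left-hand side is at least
\[
c^{-1}\iint\frac{\tilde f(x)\,u(\tau,y)}{(\tau^{1/2s}+|x-y|)^{d+2s}}\d y\d x .
\]
Let $\tau\to0$ along a sequence for which $u(\tau)\to f$ a.e., and apply Fatou's lemma. Since $f$ and $\tilde f$ are arbitrary, (a) follows.

(b) Let $L\ge4$ be a large number to be fixed. Put $\rho_k=0$ for $k\le0$, $\rho_1=1$, and $\rho_{k+1}=L^{2k}\rho_k$ for $k\ge1$. Let $l(x)$ be the integer $l\ge0$ with $\rho_l\le|x|<\rho_{l+1}$. Define
\[
K(x,y)=|x-y|^{-d-2s}\,\chi_{\{|l(x)-l(y)|\le1\}} .
\]
This kernel satisfies the upper bound in \eqref{eq:LW} and vanishes on a set of positive measure.

\emph{Condition \eqref{eq:UJS}.} Let $K(x,y)>0$, $l=l(y)$ and $\varrho\le|x-y|/4$. The function $K(\cdot,y)$ is positive on $\Omega=\{\rho_{l-1}\le|z|<\rho_{l+2}\}$. This set contains $x$ and $y$, so $\varrho\le\rho_{l+2}/2$. Moreover $\rho_{l-1}\le\rho_{l+2}/4$. Move $x$ radially by $\varrho/2$, inwards if $|x|\ge\frac58\rho_{l+2}$ and outwards otherwise. The ball of radius $\varrho/4$ around the new point lies in $B_\varrho(x)\cap\Omega$. On this ball $K(z,y)\ge(4/5)^{d+2s}K(x,y)$. This proves \eqref{eq:UJS}.

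\emph{Coercivity.} Let $B$ be a ball and $v\in H^s(B)$. Write $[v]=[v]_{H^s(B)}$. The energy of $K$ on $B$ is at least $[v]^2-2\sum_{k\ge1}I_k$, where
\[
I_k=\int_{B\cap B_{\rho_k}}\int_{B\setminus B_{\rho_{k+1}}}\frac{(v(x)-v(y))^2}{|x-y|^{d+2s}}\d y\d x .
\]
Suppose $I_k>0$. Put $\rho'=L^k\rho_k=L^{-k}\rho_{k+1}$ and $E=B\cap B_{2\rho'}$. The ball $B$ meets $B_{\rho_k}$ and has radius at least $\frac12(\rho_{k+1}-\rho_k)\ge\rho'$. So $|E|\ge c^{-1}(\rho')^d$. For $z\in E$ and $x,y$ as in $I_k$, we have
\[
|x-y|\ge\tfrac12|y|,\qquad|z-y|\le2|y|,\qquad|x-z|\le3\rho' .
\]
Insert $v(z)$ into the difference and average over $z\in E$. We get
\begin{align*}
I_k&\le\frac{c\,\rho_{k+1}^{-2s}}{|E|}\int_E\int_{B\cap B_{\rho_k}}(v(x)-v(z))^2\d x\d z+\frac{c\,\rho_k^d}{|E|}\int_E\int_B\frac{(v(z)-v(y))^2}{|z-y|^{d+2s}}\d y\d z\\
&\le c\,\big(L^{-2sk}+L^{-dk}\big)[v]^2,
\end{align*}
with $c=c(d,s)$. For $L=L(d,s)$ large, $2\sum_kI_k\le\frac12[v]^2$. This proves \eqref{eq:LW}.

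\emph{Conclusion.} By \eqref{eq:LW} and Lemma~\ref{lem:J3}, Theorem~\ref{thm:char} applies at every scale. All jumps from $B_{\rho_k}$ end in $B_{\rho_{k+1}}$. So every row of $m_r$ has finite support, and the same is true of $m_r^n$. Thus \eqref{eq:positive} fails for all $n$ and $r$, and \eqref{eq:H} fails for every $\tau$.
\end{proof}

The last example shows that the homogeneity of $\nu$ in Theorem~\ref{thm:main} cannot be replaced by two-sided bounds on its symbol.

\begin{example}\label{ex:dyadic}
Let $d=1$ and $J(x,E)=\nu(E-x)$, where $\nu=\sum_{k\in\Z}2^{-2sk}(\delta_{2^k}+\delta_{-2^k})$. Then \eqref{J1} holds and $\psi(\xi)\asymp|\xi|^{2s}$. This gives \eqref{J3} and the second inequality in \eqref{J2}.

For the first inequality in \eqref{J2}, let $B$ be an interval. Let $D(z)$ be the $L^2$ norm of $v(\cdot+z)-v$ on $B\cap(B-z)$. The binary expansion of $z\in[2^l,2^{l+1})$ gives $D(z)\le\sum_{k\le l}D(2^k)$. By Young's inequality for convolutions,
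\[
[v]^2_{H^s(B)}\le c\sum_l2^{-2sl}\Big(\sum_{k\le l}D(2^k)\Big)^2\le c\sum_k2^{-2sk}D(2^k)^2\le c\,\cE_B(v).
\]

If $m^n(0,j)>0$, then $j$ is a sum of at most $n$ numbers $\pm2^k$ with $k\ge0$. Such sums occupy at most $(2l+1)^n$ residue classes modulo $2^l$. For large $l$ this is fewer than $2^l$. So \eqref{eq:positive} fails, and by Theorem~\ref{thm:char} so does \eqref{eq:H} at $\tau=1$.
\end{example}

\end{document}
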